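# THE WANDERING EXPONENT 2/3 FOR A BROWNIAN POLYMER IN A CONTINUOUS GAUSSIAN ENVIRONMENT

Claude

*Autonomous unpublished manuscript*

We consider a one-dimensional Brownian polymer in a Gaussian medium which is white in time and has a fixed spatial covariance $Q$, nonincreasing on $\mathbb R_+$. For a class of covariances which includes exponential, Gaussian, integrable power-law and compactly supported ones, we prove that at every temperature the polymer wanders on the scale $t^{2/3}$ and its free energy has variance of order $t^{2/3}$. The corresponding lower bounds in mean need no assumption on the decay of $Q$. No exact solvability is used.

## 1. Introduction.

Let $P$ be the Wiener measure started at $0$. Let $W$ be a centered Gaussian field on $\mathbb R_+\times\mathbb R$, defined under a probability $\mathbf P$, with

$$\mathbf E[W(t,x)W(s,y)]=(t\wedge s)\,Q(x-y).$$

A path $b$ collects the energy $H_t(b)=\int_0^tW(ds,b_s)$. At inverse temperature $\beta>0$, the polymer measure is

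$$G_t(db)=Z_t^{-1}e^{\beta H_t(b)}P(db),\qquad Z_t=E_P[e^{\beta H_t(b)}].$$

We write $\langle\cdot\rangle$ for averages under polymer measures, $\bar G_t=\mathbf E\,G_t$ for the annealed law, and $b_t^*=\sup_{s\le t}|b_s|$. The wandering exponent is the infimum of those $\alpha$ for which $\bar G_t(b^*_t\le t^\alpha)\to1$. For short-range $Q$ it is conjectured to be $2/3$, with $\log Z_t$ fluctuating on the scale $t^{1/3}$.

The model was introduced by Rovira and Tindel [14]. Adapting the work of Petermann [11], Bezerra, Tindel and Viens [4] showed that $\langle b_t^*\rangle\ge t^{3/5-\varepsilon}$ with probability tending to one, when $Q$ is decreasing and $O(|x|^{-3-\theta})$. Lacoin [8] removed the $\varepsilon$ and required only $Q\in L^1$. He also obtained the lower bound $3/(4+q)$ when $Q(x)\asymp|x|^{-q}$ with $q<1$, and extended Méjane's upper bound $3/4$ [9] to this model. To our knowledge, $3/5$ and $3/4$ have remained the best bounds for short-range $Q$. The value $2/3$ is known for solvable models, such as space-time white noise [1] and the polymers of [15, 16]. Outside the solvable class, a polynomial improvement of the linear variance bound was obtained only recently, for rotationally invariant first passage percolation [3].

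We use two hypotheses. The first is weaker than that of [4].

**Hypothesis 1.1.** *$Q$ is a continuous, even, nonnegative covariance function, nonincreasing on $\mathbb R_+$ and not constant.*

**Hypothesis 1.2.** *One of the following holds.*

(a) *$Q$ is integrable and $Q(x)=\int_{|x|}^\infty\kappa$, where $\kappa(x+y)\le\kappa(x)+\kappa(y)$ for all $x,y>0$.*

(b) *$Q$ is Lipschitz and compactly supported.*

**Theorem 1.3.** *Assume Hypotheses 1.1 and 1.2, and let $\beta>0$. There are $c,C>0$ such that, for all large $t$,*

$$\bar G_t(b_t^*> z\,t^{2/3})\le Cz^{-3},\qquad z\ge1,\tag{1.1}$$

$$\bar G_t(b_t^*\le t^{2/3}/z)\le Ce^{-cz^{3/2}},\qquad 1\le z\le t^{2/3},\tag{1.2}$$

$$ct^{2/3}\le \mathbf{Var}(\log Z_t)\le Ct^{2/3}.\tag{1.3}$$

**Theorem 1.4.** *Assume only Hypothesis 1.1, and let $\beta>0$. There is $c>0$ such that, for all large $t$,*

$$\mathbf E\langle b_t^*\rangle\ge ct^{2/3},\qquad \mathbf{Var}(\log Z_t)\ge ct^{2/3}.$$

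*Moreover, $\lim_{t\to\infty}\bar G_t(b^*_t\le t^\alpha)=0$ for $\alpha<8/13$, and $\liminf_{t\to\infty}\bar G_t(b^*_t\le t^\alpha)=0$ for $\alpha<2/3$. In particular, the wandering exponent is at least $2/3$.*

Our starting point is due to Gu and Quastel [5]. They express the spatial covariance of the free energy through two polymers by Gaussian integration by parts, and observe that everything after the first meeting of the two paths cancels. They then apply Itô's formula to a primitive of $Q$ and show that the stochastic integral disappears in the white noise limit. Related identities were found for the O'Connell–Yor polymer [12] and the directed landscape [6].

Here $Q$ stays fixed, so no such exact evaluation is available, and we replace it by inequalities. The main ones are Proposition 5.1, which shows that the stochastic integral has a sign, and Propositions 6.1 and 6.2. The use of tilts and of an auxiliary Brownian-like potential is in the spirit of [1, 15]. The chaining and slab arguments of Section 3 are familiar from last passage percolation; see, for instance, [2].

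Section 2 collects preliminaries. Section 3 discusses the hypotheses and reduces both theorems to two propositions. Section 4 contains the covariance identity, Section 5 an inequality for three polymers, and Section 6 two local estimates. The two propositions are proved in Section 7.

## 2. Preliminaries; tilted polymers; ordering.

For the construction of $H_t(b)$ we refer to [4], Section 2. These variables form a centered Gaussian family with covariance $\int_0^tQ(b_s-b_s')\,ds$, and disjoint time intervals contribute independently.

### 2.1. Tilts.

We need a slightly larger family of models on an interval $[0,T]$. The reference law $P$ is either the Wiener measure (the *free* case) or the Brownian bridge from $0$ to $0$ (the *pinned* case). The Hamiltonian is

$$\mathcal H(b)=\beta H_T(b)+g(b_{u_0}).$$

Here $g$ is a smooth, centered, stationary Gaussian process, independent of $W$, whose covariance $K$ is nonincreasing on $\mathbb R_+$. Unless stated otherwise, $g=0$. Let $\Gamma(b,b')$ be the covariance of $\mathcal H$, and let $\Gamma_0=\Gamma(b,b)$.

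Fix a time $u\in(0,T]$, with $u<T$ in the pinned case. Put $a(s)=a_u(s)=E_P[b_sb_u]\in[0,u]$, and define

$$G^\theta(db)=\frac{e^{\theta b_u+\mathcal H(b)}}{Z^\theta}P(db),\qquad 
\Phi(\theta)=\log Z^\theta-\frac{\theta^2a(u)}2,\qquad \Delta(\theta)=\Phi(\theta)-\Phi(0).$$

By Girsanov's theorem, $\Phi(\theta)=\log E_P[e^{\mathcal H(b+\theta a)}]$. The field $\mathcal H(\cdot+\theta a)$ has the same law as $\mathcal H$. Hence $\Phi$ is stationary, and $\bar G^\theta$ is the image of $\bar G=\bar G^0$ under $b\mapsto b+\theta a$. Since $\Phi'(\theta)=\langle b_u\rangle_\theta-\theta a(u)$,

$$\mathbf E|\Phi'(\theta)|\le\mathbf E\langle|b_u|\rangle,\qquad \mathbf E|\Delta(\theta)|\le|\theta|\,\mathbf E\langle|b_u|\rangle.\tag{2.1}$$

We also have $\langle e^{\theta b_u}\rangle\le e^{\theta^2u/2+\Delta(\theta)}$, and $\bar G$ is invariant under $b\mapsto-b$. Therefore, for $\theta,x>0$,

$$\theta\,\mathbf E\langle|b_u|\rangle\le\mathbf E\log\langle e^{\theta|b_u|}\rangle\le\log2+\frac{\theta^2u}2+\mathbf E|\Delta(\theta)|+\mathbf E|\Delta(-\theta)|,\tag{2.2}$$

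$$\bar G(|b_u|>x)\le2e^{-x^2/4u}+2\,\mathbf P\big(\Delta(x/u)>x^2/4u\big).\tag{2.3}$$

Finally, apply Jensen's inequality to the partition functions. It shows that the annealed law of one or two polymers has density at most $e^{8\Gamma_0}$ with respect to its law in the absence of environment.

### 2.2. Ordering.

**Lemma 2.1.** *Fix the environment and times $s<s'<s''$.*

(i) *The laws of $b_{s'}$ given $b_s$, and given $(b_s,b_{s''})$, are stochastically nondecreasing in the given positions.*

(ii) *Let two polymers have the same transition probabilities after time $s$. If the likelihood ratio of their positions is nondecreasing at time $s$, it is nondecreasing at time $s'$.*

(iii) *Let $X=(X^1,\dots,X^n)$ be independent polymers with the same transition probabilities after time $s$. If $\chi$ is antisymmetric on $\mathbb R^n$ and nonnegative on $\{z_1>\dots>z_n\}$, then so is $z\mapsto\langle\chi(X_{s'})\mid X_s=z\rangle$.*

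*Proof.* Exchanging the continuations of two paths at a meeting time preserves both the Wiener measure and the sum of their energies. The argument of Karlin and McGregor [7] therefore applies to the point-to-point partition functions. It gives $\det[Z(s,x_i;s',y_j)]\ge0$ when the $x_i$ and the $y_j$ are decreasing. A transition density of the polymer is $Z(s,x;s',y)$ multiplied by a positive function of $x$ and a positive function of $y$. Items (i) and (ii) follow from the case $n=2$, and (iii) follows by antisymmetrization. $\square$

### 2.3. Smoothing.

Convolve $W$ in space with an even, unimodal, smooth approximation of the identity. We take it Gaussian in general, and compactly supported under Hypothesis 1.2(b). The resulting covariances $Q_n$ satisfy Hypothesis 1.1, and 1.2(b) is preserved with uniform constants.

Hypothesis 1.2(a) is preserved too. Extend $\kappa=-Q'$ as an odd function and set

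$$\mathcal C(z_1,z_2,z_3)=\kappa(z_1-z_2)+\kappa(z_2-z_3)+\kappa(z_3-z_1).\tag{2.4}$$

This function is antisymmetric, and subadditivity says that it is nonnegative on $\{z_1>z_2>z_3\}$. By the reflection principle, the heat flow on $\mathbb R^3$ preserves both properties.

As $n\to\infty$, the energies converge in $L^2(\mathbf P)$, uniformly in the path. Hence free energies converge in $L^2$, and annealed laws converge in total variation with uniformly bounded densities. The inequalities below concern such quantities and have constants uniform in $n$, so they pass to the limit. *In proving them we assume that $Q$ is smooth, with $\kappa=-Q'$.*

## 3. Discussion of hypotheses and results; strategy of proof.

Subadditivity holds whenever $\kappa(x)/x$ is nonincreasing, and in particular whenever $Q$ is convex on $\mathbb R_+$. Thus Hypothesis 1.2(a) covers:

- $e^{-|x|^p}$ for $0<p\le2$, which includes Petermann's exponential covariance;
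- $(1+|x|)^{-q}$ and $(1+x^2)^{-q/2}$ for every $q>1$.

Hypothesis 1.2(b) covers white noise convolved in space with any bounded, even, unimodal kernel of compact support.

Some decay is necessary for (1.1), since Lacoin's bound $3/(4+q)$ exceeds $2/3$ for $q<1/2$. On the other hand, we do not prove Theorem 1.3 for every integrable $Q$ satisfying Hypothesis 1.1. If the support is unbounded and $\kappa$ is not subadditive, we obtain only Theorem 1.4. That theorem still improves the result of [4] under its own hypothesis, because $8/13>3/5$.

Here is the idea. Let $X$ be a tilted polymer, $Y$ an untilted one, and $D=X-Y$. The growth in $\theta$ of $\mathbf E\Delta(\theta)^2$ is governed by $\int\kappa(D_s)\,ds$. Only the excursion of $D$ that straddles the time $u$ contributes, and its contribution is nonnegative. We show that it is of order one when the paths separate and meet again. Then $\Delta(\theta)$ has size $(\theta u)^{1/2}$, which balances the elastic energy $\theta^2u$ when the displacement $\theta u$ is $u^{2/3}$. The rigorous statements are as follows.

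**Proposition 3.1.** *Assume Hypotheses 1.1 and 1.2. There is $C$, independent of $T,u,\theta$ and $t$, such that:*

(i) *$\mathbf E\Delta(\theta)^2\le Cu\theta$ for $\theta>0$, in both the free and the pinned case;*

(ii) *$\mathbf{Var}(\log Z_t)\le C(1+\mathbf E\langle b^*_t\rangle)$.*

**Proposition 3.2.** *Assume Hypothesis 1.1. There are $\varepsilon,v_0>0$ such that, for $v\ge v_0$ and $T=4v$, in both the free and the pinned case,*

$$\max_{u\in\{v,2v,3v\}}\mathbf E\langle|b_u|\rangle\ge\varepsilon v^{2/3}.$$

To amplify the last bound we use independent time slabs. Let $\bar G^{\rm pin}$ denote the annealed pinned law with $T=4v$.

**Lemma 3.3.** *For $0<u<4v$ and $x>0$,*

$$\bar G_t(b^*_t\le x)\le\big(1-\bar G^{\rm pin}(b_u>2x)\big)^{\lfloor t/4v\rfloor}.$$

*Proof.* Condition on the positions at the multiples of $4v$. On $\{b_t^*\le x\}$ they are all at least $-x$, and the pieces between them are independent point-to-point polymers. By Lemma 2.1(i), the probability that a piece is below $x$ at relative time $u$ is at most the same probability for the polymer from $-x$ to $-x$ in that slab. These upper bounds are independent, with mean $\bar G^{\rm pin}(b_u\le2x)$. $\square$

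*Proof of Theorem 1.4.* Proposition 3.2 with $T=t$ gives the bound on $\mathbf E\langle b_t^*\rangle$. By stationarity, $\mathbf E|\Delta(\pm\theta)|\le2\,\mathbf{Var}(\log Z_t)^{1/2}$. Taking $\theta=\delta t^{-1/3}$ in (2.2), with $\delta$ small, gives the variance bound.

Now consider the pinned case, with $u$ given by Proposition 3.2. Gaussian concentration gives $\mathbf P(\Delta>y)\le\exp(-y^2/8\Gamma_0)$, so by (2.3),

$$\bar G^{\rm pin}(|b_u|>x)\le2e^{-cx^2/v}+2e^{-cx^4/v^3}.$$

Thus the range $x>v^{3/4}\log v$ contributes $o(1)$ to $\int_0^\infty\bar G^{\rm pin}(|b_u|>x)\,dx\ge\varepsilon v^{2/3}$. For large $v$ there is therefore $x\in[\varepsilon v^{2/3}/2,\ v^{3/4}\log v]$ with

$$x\,\bar G^{\rm pin}(b_u>x)\ge cv^{2/3}/\log v.$$

By Lemma 3.3, $\bar G_t(b^*_t\le x/2)\le Cv^{-c}$ whenever $t\ge xv^{1/3}\log^2v$.

For a given $t$, define $v$ by $t=v^{13/12}\log^3v$. Then $x\ge t^{8/13-o(1)}$, which proves the limit statement. For a given $v$, take instead $t=xv^{1/3}\log^2v\le Cx^{3/2}\log^2x$. This proves the $\liminf$ statement. $\square$

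*Proof of Theorem 1.3.* Proposition 3.1(i) and (2.3) give, in both the free and the pinned case and for every $T$,

$$\bar G(|b_u|>x)\le2e^{-x^2/4u}+Cu^2x^{-3}.\tag{3.1}$$

*Step 1: the upper bounds.* Let $x=zt^{2/3}$ and $x_k=2^{-k/8}x/25$, so that $\sum_{k\ge0}2x_k\le x$. If $b^*_t>x$, some dyadic interval $[s,s']$ of length $2^{-k}t$ has $|b_{s'}-b_s|>2x_k$. Take the smallest such $k$ and the first such interval. Then $|b_s|\le x$.

Cover $[-x,x]$ by $C2^{k/8}$ intervals of length $x_k$. By Lemma 2.1(i), we may compare the continuation of $b$ after time $s$ with the polymers started at the two ends of the interval containing $b_s$. Applying (3.1) to these, we get

$$\bar G_t(b^*_t>x)\le C\sum_{k\ge0}2^{9k/8}\Big(e^{-cz^22^{3k/4}}+2^{-13k/8}z^{-3}\Big)\le Cz^{-3}.$$

This is (1.1). Proposition 3.1(ii) and Theorem 1.4 now give (1.3).

*Step 2: the lower bound.* Take the pinned case and $u$ as in Proposition 3.2. By (3.1), $\mathbf E\langle b_u^2\rangle\le Cv^{4/3}$. The Paley–Zygmund inequality and symmetry give $\bar G^{\rm pin}(b_u>\varepsilon v^{2/3}/2)\ge c$. With $x=\varepsilon v^{2/3}/4$, Lemma 3.3 yields

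$$\bar G_t(b_t^*\le x)\le C\exp(-ctx^{-3/2})$$

for all large $x$, and hence for all $x\ge1$ after changing $c$. This is (1.2). $\square$

The rest of the paper proves Propositions 3.1 and 3.2.

## 4. Covariance computations.

Let $\theta>0$. Given the environment, let $X\sim G^\theta$ and $Y\sim G^0$ be independent, and set $D=X-Y$ and $\Delta=\Delta(\theta)$. Define

$$J(b,b')=\beta^2\int_0^Ta(s)\,\kappa(b_s-b'_s)\,ds-a(u_0)K'(b_{u_0}-b'_{u_0}).$$

The next lemma is a variant of the formula of [5].

**Lemma 4.1.** *If $\xi\in C^1(\mathbb R)$ has bounded derivative, then*

$$\mathbf E[\Phi'(\theta)\xi(\Delta)]=\mathbf E[\xi'(\Delta)\langle J(X,Y)\rangle].\tag{4.1}$$

*Similarly, let $h(r)=\log E_P[e^{\beta H_T(r+b)}]$ in the free case, and let $D$ be the difference of independent polymers started at $r$ and at $0$. Then*

$$-\frac d{dr}\mathbf{Cov}(h(r),h(0))=\beta^2\int_0^T\mathbf E\langle\kappa(D_s)\rangle\,ds.\tag{4.2}$$

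*Proof.* Let $\mathcal H'(b)$ be the derivative of $\mathcal H(b+\eta a)$ at $\eta=0$. Then $\Phi'(\theta)=\langle\mathcal H'(X)\rangle$, and $\mathbf{Cov}(\mathcal H'(b),\mathcal H(b'))=-J(b,b')$. With $\tilde X$ an independent replica of $X$, Gaussian integration by parts gives

$$\mathbf E[\xi(\Delta)\langle\mathcal H'(X)\rangle]=\mathbf E[\xi(\Delta)\langle J(X,\tilde X)-J(X,X)\rangle]+\mathbf E[\xi'(\Delta)\langle J(X,Y)-J(X,\tilde X)\rangle].$$

Since $J$ is antisymmetric, only the term with $J(X,Y)$ survives. For (4.2), repeat the computation with $a\equiv1$ and $\xi(x)=x$, and use $\mathbf E[h'(r)h(r)]=0$. $\square$

Let $\Psi$ be either $1$ or $e^{-|\Delta|/\sigma}$ with $\sigma\ge1$. For deterministic paths, put

$$R(X,Y)=\mathbf E\Big[\frac{\Psi}{Z^\theta Z^0}\,e^{\mathcal H(X)+\mathcal H(Y)}\Big],$$

so that $\mathbf E[\Psi\langle f(X,Y)\rangle]=E_{P\otimes P}[e^{\theta X_u}Rf]$. The Cameron–Martin formula gives

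$$R(X,Y)=e^{\Gamma_0+\Gamma(X,Y)}\;\mathbf E\Big[\frac{\Psi}{Z^\theta Z^0}\big(\mathcal H+\Gamma(\cdot,X)+\Gamma(\cdot,Y)\big)\Big],\tag{4.3}$$

where the fraction is evaluated in the shifted environment. In particular, $R$ depends only on $m=(X+Y)/2$ and $\rho=|D|$. Define the positive measure

$$M(dm,d\rho)=e^{\theta m_u}\sinh(\theta\rho_u/2)\,R(m,\rho)\,(P\otimes P)(dm,d\rho).$$

Since $\sinh\le\cosh$ and $\Psi\le1$, this measure is dominated by the annealed law of $(m,\rho)$.

**Lemma 4.2.** (i) *For every bounded odd function $\chi$,*

$$\mathbf E[\Psi\langle\chi(D_s)\rangle]=M\big(\chi(\rho_s);\ \rho\text{ has no zero between }u\text{ and }s\big).$$

*This is nonnegative if $\chi\ge0$ on $\mathbb R_+$.*

(ii) *If $\sup_b|\Gamma(b,X)-\Gamma(b,X')|\le\eta$ and $\sup_b|\Gamma(b,Y)-\Gamma(b,Y')|\le\eta$, then*

$$|\log R(X,Y)-\log R(X',Y')|\le10\eta.$$

*Proof.* Under $P\otimes P$, given $(m,\rho)$, the excursions of $D$ carry independent symmetric signs. Averaging $e^{\theta D_u/2}\chi(D_s)$ over these signs gives (i). For (ii), use (4.3). Each of $\Gamma(X,Y)$, $\log Z^\theta$ and $\log Z^0$ changes by at most $2\eta$, and $\log\Psi$ changes by at most $4\eta$. $\square$

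## 5. Interaction between three polymers.

Take $g=0$. Let $P_x$ be the law on $[0,T]$ of the solution of $db_s=-\mu_sb_s\,ds+dB_s$ with $b_0=x$. Here either $\mu_s=0$ (Brownian motion) or $\mu_s=1/(T-s)$ (bridge to $0$).

An *ordered pair* consists of two polymers $X,Y$, independent given the environment, with laws

$$G_i(db)=Z_i^{-1}e^{\beta H_T(b)}\int\nu_i(dx)P_x(db),\qquad i=1,2.$$

The $\nu_i$ are deterministic probability measures with finite first moments, and $d\nu_1/d(\nu_1+\nu_2)$ is nondecreasing. By Lemma 2.1(ii),

$$\langle\chi(D_s)\rangle\ge0\quad\text{for every odd }\chi\text{ which is nonnegative on }\mathbb R_+.\tag{5.1}$$

**Proposition 5.1.** *Assume Hypothesis 1.2(a) and let $F(x)=\int_0^xQ$. Every ordered pair satisfies*

$$\int_0^T\mathbf E\langle\kappa(D_s)\rangle\,ds\le\mathbf E\langle F(D_0)-F(D_T)\rangle\le\tfrac12\|Q\|_{L^1}.$$

*Proof.* The second inequality follows from (5.1). We prove the first.

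*Step 1: Itô's formula.* Let $B^1,B^2$ drive $X,Y$ under the reference law. Then

$$\int_0^T\kappa(D_s)\,ds=F(D_0)-F(D_T)-\int_0^T\mu_sD_sQ(D_s)\,ds+\int_0^TQ(D_s)\,d(B^1_s-B^2_s).\tag{5.2}$$

Multiply by the annealed density $R(X,Y)=\mathbf E[e^{\beta H_T(X)+\beta H_T(Y)}/Z_1Z_2]$ and integrate. By (5.1), the term containing $\mu$ contributes a nonpositive amount. It remains to show the same for the stochastic integral.

*Step 2: the relative drift.* Formula (4.3) holds for $R$, and shows that it is bounded with bounded derivative. Let $\partial^i_s$ denote the Malliavin derivative with respect to $B^i$. Then $\partial^1_sX_{s'}=k(s,s')\ge0$ for $s'>s$, where $k=1$ or $k=(T-s')/(T-s)$.

Put $\lambda=G_1+G_2$, a measure of mass $2$. Differentiating (4.3) and undoing the shift, we find

$$\partial^1_sR=\beta^2\int_s^Tk(s,s')\,\mathbf E\Big[\frac{e^{\beta H_T(X)+\beta H_T(Y)}}{Z_1Z_2}\Big(-\kappa(X_{s'}-Y_{s'})+\int\kappa(X_{s'}-V_{s'})\,\lambda(dV)\Big)\Big]ds'.$$

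The formula for $\partial^2_sR$ is the same with $X$ and $Y$ exchanged. In the difference, the inner parenthesis becomes $-\int\mathcal C(X_{s'},Y_{s'},V_{s'})\,\lambda(dV)$, with $\mathcal C$ as in (2.4).

By the duality between the Itô integral and the Malliavin derivative ([10], Section 1.3), the stochastic integral in (5.2) contributes $-\beta^2\iint_{s<s'}k(s,s')\,\mathbf E[I(s,s')]\,ds\,ds'$, where

$$I(s,s')=\int Q(X_s-Y_s)\,\mathcal C(X_{s'},Y_{s'},V_{s'})\,G_1(dX)\,G_2(dY)\,\lambda(dV).$$

*Step 3: $I(s,s')\ge0$ in every environment.* Let $\lambda_s$ be the marginal of $\lambda$ at time $s$, and let $p$ be the density of the corresponding marginal of $G_1$ with respect to $\lambda_s$. By Lemma 2.1(ii), $p$ is nondecreasing.

Let $\bar{\mathcal C}(z)$ be the conditional mean of $\mathcal C(X_{s'},Y_{s'},V_{s'})$ given the three positions $z$ at time $s$. By subadditivity and Lemma 2.1(iii), $\bar{\mathcal C}$ is antisymmetric and nonnegative on $\{z_1>z_2>z_3\}$. Writing $p_i=p(z_i)$ and $Q_{ij}=Q(z_i-z_j)$, we have

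$$I=\int p_1(1-p_2)\,Q_{12}\,\bar{\mathcal C}\,d\lambda_s^{\otimes3}.$$

Antisymmetrizing over the six permutations gives

$$I=\int_{z_1>z_2>z_3}\Big[(p_1-p_2)(Q_{12}-Q_{13})+(p_2-p_3)(Q_{23}-Q_{13})\Big]\,\bar{\mathcal C}\,d\lambda_s^{\otimes3}.$$

Every factor is nonnegative, because $p$ is nondecreasing and $Q$ is nonincreasing on $\mathbb R_+$. $\square$

## 6. Application of the Cameron–Martin bound.

By Lemma 4.2(ii), changing two paths during a bounded time changes their annealed weight by a controlled factor. Local questions therefore reduce to Brownian computations. Let $n_p$ denote the centered Gaussian density of variance $2p$.

The first estimate says that a meeting always contributes to $\int\kappa(D_s)\,ds$.

**Proposition 6.1.** *In the setting of Section 4, take $T=4v$, $u=v\ge3$ and $u_0=3v$, and assume $|K'|\le1$. Let $\tau$ be the first zero of $\rho$ after time $v$. There is $c>0$, depending only on $\beta$ and $Q$, such that*

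$$\int_{2v}^{3v}M(\kappa(\rho_s);\tau>s)\,ds\ge c\,M(2v<\tau\le3v).$$

*Proof.* Fix $s_0\in[2v,3v]$. Condition $P\otimes P$ on $m$, on $\rho$ outside the window $(s_0-1,s_0+2)$, and on $\tau>s_0-1$. In the window, $\rho$ is then a reflected Brownian bridge of variance $2$, from some $y>0$ to some $y'\ge0$. The only factor in the density of $M$ which is not yet determined is $R$.

*Step 1: the reference law.* For $s\in[s_0,s_0+1]$, put $p=s-s_0+1$ and $p'=3-p$. Both lie in $[1,2]$. Up to a common normalization, the density of $\tau$ at $s$ is

$$\frac yp\,n_p(y)\cdot2n_{p'}(y'),$$

while the density of $\rho_s$ at $z>0$ on $\{\tau>s\}$ is

$$\big(n_p(y-z)-n_p(y+z)\big)\big(n_{p'}(y'-z)+n_{p'}(y'+z)\big).$$

Since $\sinh x\ge x$ and $\cosh x\ge1$, the second is at least $ze^{-z^2/2}$ times the first.

*Step 2: the weight $R$.* Let $\rho^\circ$ agree with $\rho$ outside the window and interpolate linearly through $(s_0-1,y)$, $(s,0)$ and $(s_0+2,y')$.

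Condition further either on $\tau=s$, in which case we set $z=0$, or on $\{\tau>s,\rho_s=z\}$. Before time $s$, $\rho$ is a three-dimensional Bessel bridge from $y$ to $z$. It is therefore the norm of a Brownian bridge in $\mathbb R^3$ between points of norms $y$ and $z$, the second being random (see [13], Chapter XI). After time $s$, it is the modulus of a Brownian bridge from $z$ to $\pm y'$. Consequently $\|\rho-\rho^\circ\|_\infty\le z+N$, where $N$ has Gaussian tails uniformly in all parameters.

Lemma 4.2(ii), with $\eta=3\beta^2Q(0)+\|\rho-\rho^\circ\|_\infty$, gives

$$|\log R(m,\rho)-\log R(m,\rho^\circ)|\le C(1+z+N).$$

So the conditional mean of $R$ is at most $CR(m,\rho^\circ)$ in the first case, and at least $ce^{-Cz}R(m,\rho^\circ)$ in the second. Together with Step 1, this shows that for almost every $s\in[2v,3v]$,

$$M(\kappa(\rho_s);\tau>s)\ge c\Big(\int_0^\infty ze^{-z^2/2-Cz}\kappa(z)\,dz\Big)\frac{M(\tau\in ds)}{ds}.$$

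The integral is positive because $Q$ is not constant, and it stays bounded below under the smoothing of Section 2.3. $\square$

The second estimate replaces Proposition 5.1 when $Q$ has compact support. It says that two nearby paths meet with a probability comparable to that of being nearby.

**Proposition 6.2.** *Assume Hypothesis 1.2(b), with $Q$ supported in $[-r_0,r_0]$. Every ordered pair satisfies*

$$\int_0^T\mathbf E\langle\kappa(D_s)\rangle\,ds\le C\,\mathbf E\big\langle\mathbf 1\{\textstyle\inf_{s\le T}|D_s|\le r_0\}\big\rangle.$$

*Proof.* Let $\tau$ be the first meeting time, and let $\mathbb P$ be the joint law of the environment and the two paths. Exchanging the paths after $\tau$ shows that

$$\mathbf E\langle\kappa(D_s)\rangle\le\|\kappa\|_\infty\,\mathbb P(\tau>s,|D_s|\le r_0).$$

We claim that, for integers $j\ge0$ with $j+3<T$ and for $s\in[j+1,j+2]$,

$$\mathbb P(\tau>j,\ |D_s|\le r_0)\le C\,\mathbb P(j<\tau\le j+3).\tag{6.1}$$

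The proposition follows by summing over $j$, since the remaining times have measure at most $3$.

*Step 1: removing the environment.* Condition on the paths up to time $j$ and on the environment outside $[j,j+3]$. On this window, the law of the pair has density proportional to

$$R_j(X,Y)\,f(X_{j+3})\,f(Y_{j+3})$$

with respect to two independent Brownian motions. Here $f$ is the partition function of the remaining time interval, and it is *the same for both paths*. The factor $R_j$ is defined like $R$, with only the environment in the window averaged out. By the proof of Lemma 4.2(ii), two values of $R_j$ differ by a factor of at most $e^{30\beta^2Q(0)}$. It therefore suffices to treat $R_j\equiv1$, with constants uniform in $f$ and in the starting points.

*Step 2: the Brownian estimate.* We may assume that the starting points are $\pm y/2$ with $y>0$. Put $\nu(d\zeta)=e^{-\zeta^2/6}f(\zeta)\,d\zeta$ and $y'=\zeta-\zeta'$. The endpoints $(\zeta,\zeta')$ have law proportional to $e^{yy'/6}\nu(d\zeta)\nu(d\zeta')$.

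Given the endpoints, $D$ is a bridge of variance $2$ from $y$ to $y'$, and it hits zero with probability $1\wedge e^{-yy'/3}$. So the meeting event has weight

$$\iint e^{-y|y'|/6}\,\nu(d\zeta)\nu(d\zeta').\tag{6.2}$$

Let $p=s-j$ and $p'=3-p$. For $|z|\le r_0$,

$$e^{yy'/6}\,\frac{n_p(y-z)\,n_{p'}(y'-z)}{n_3(y-y')}\le C\exp\Big(\frac{y^2+y'^2}{12}-\frac{(y-z)^2+(y'-z)^2}{8}\Big)\le Ce^{-(y^2+y'^2)/48}.$$

Hence $\{|D_s|\le r_0\}$ has weight at most $Ce^{-y^2/48}\iint e^{-y'^2/48}\,\nu(d\zeta)\nu(d\zeta')$.

Partition $\mathbb R$ into unit intervals $U$, and divide each into $\lceil y\rceil$ equal intervals $U'$. By the Cauchy–Schwarz inequality,

$$\iint e^{-y'^2/48}\,\nu(d\zeta)\nu(d\zeta')\le C\sum_U\nu(U)^2\le C\lceil y\rceil\sum_{U'}\nu(U')^2.$$

The last sum is at most $e^{1/6}$ times (6.2), and $\lceil y\rceil e^{-y^2/48}$ is bounded. This proves (6.1). $\square$

## 7. Proofs of Propositions 3.1 and 3.2.

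### 7.1. Proof of Proposition 3.1.

(i) Consider the pair $X\sim G^\theta$, $Y\sim G^0$. Conditionally on the environment in $[0,u]$, its restriction to $[u,T]$ is an ordered pair, with $\nu_1(dx)$ proportional to $e^{\theta x}\nu_2(dx)$. Conditionally on the environment in $[u,T]$, its time-reversed restriction to $[0,u]$ is also an ordered pair, with bridges as reference laws.

Proposition 5.1 or 6.2 thus gives $\int_0^T\mathbf E\langle\kappa(D_s)\rangle\,ds\le C$. The integrand is nonnegative and $0\le a\le u$. Hence (4.1) with $\xi(x)=x$ yields

$$\frac12\frac d{d\theta}\mathbf E\Delta(\theta)^2\le C\beta^2u,$$

which proves (i).

(ii) Take $T=t$. Since $Q$ vanishes at infinity, spatial translations of $W$ are mixing, so $\mathbf{Cov}(h(r),h(0))\to0$ as $r\to\infty$. By (4.2),

$$\mathbf{Var}(\log Z_t)=\beta^2\int_0^\infty dr\int_0^t\mathbf E\langle\kappa(D_s)\rangle\,ds,$$

where the pair starts from $r$ and $0$.

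Under Hypothesis 1.2(a), Proposition 5.1 bounds the inner integral by

$$\mathbf E\langle F(r)-F(D_t)\rangle\le\int_0^\infty Q(r-y)\cdot2\bar G_t(|b_t|>y/2)\,dy.$$

Integrating in $r$ gives $\mathbf{Var}(\log Z_t)\le4\beta^2\|Q\|_{L^1}\mathbf E\langle|b_t|\rangle$.

Under Hypothesis 1.2(b), Proposition 6.2 bounds the inner integral by $2C\,\bar G_t(b^*_t\ge(r-r_0)/2)$. Integrating in $r$ again gives the claim. $\square$

### 7.2. Proof of Proposition 3.2.

Let $w$ denote the maximum in the statement, and suppose that $w<\varepsilon v^{2/3}$ with $\varepsilon\le1$. Then polymers are nearly straight, and a small tilt must separate two of them. We add a potential $g$ at time $3v$, so that a separated pair contributes to $J$ whether or not it meets again. This will contradict (4.1).

Set $L=\Lambda v^{2/3}$ and $A=\gamma v^{2/3}$. The constants $\Lambda\ge1$, $\gamma\le1$, $\varepsilon$ and $v_0$ will be chosen in this order.

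Take $u_0=3v$, and let $K$ be the convolution of $Le^{-|x|/L}$ with a Gaussian kernel. Then $K(0)\le L$ and $|K'|\le1$. By the density bound of Section 2.1, there is $\iota>0$, independent of this kernel, such that any two polymers in the model with $g$ satisfy

$$\mathbb P(|D_{3v}|<\iota)\le1/16,\tag{7.1}$$

where $\mathbb P$ is the annealed law of the pair. We choose the kernel so narrow that $-K'\ge1/4$ on $[\iota,L]$. A superscript $g$ marks quantities in the model with the potential.

*Step 1: the potential does not move the polymer far.* We claim that, for an absolute constant $C_1\ge1$,

$$\mathbf E\langle|b_u|\rangle^g\le w_1:=C_1\Lambda^{1/2}v^{2/3},\qquad u\in\{v,3v\}.\tag{7.2}$$

Let $\theta_0=v^{-1/3}$ and $g_*=\sup_y(|g(y)|-\theta_0|y|)$. We have $\mathbf E(g(x)-g(y))^2\le2|x-y|$. Comparison with Brownian motion and Gaussian concentration then show that $S=\sup_{[0,L]}|g|$ satisfies $\mathbf ES^2\le CL$. Summing over intervals of length $L$,

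$$\mathbf Eg_*\le2\,\mathbf ES+2\sum_{j\ge1}\mathbf E(S-j\theta_0L)_+\le C\Lambda^{1/2}v^{1/3}.$$

Using Jensen's inequality for the lower bound, we have

$$|\Phi^g(0)-\Phi(0)|=\big|\log\langle e^{g(b_{3v})}\rangle\big|\le g_*+\log\langle e^{\theta_0|b_{3v}|}\rangle.$$

By (2.1) and (2.2), the last term has mean at most $Cv^{1/3}$. For either tilting time $u$, the process $\Phi^g-\Phi$ is stationary. Hence

$$\mathbf E|\Delta^g(\pm\theta_0)|\le\theta_0w+2\,\mathbf E|\Phi^g(0)-\Phi(0)|\le C\Lambda^{1/2}v^{1/3}.$$

Now (2.2), applied in the model with $g$, gives (7.2). We fix $\Lambda$ so large that

$$(2w_1+21v^{2/3})/L\le1/16.\tag{7.3}$$

*Step 2: the polymer is nearly straight.* Let $\ell(b)=b_{2v}-\frac23b_{3v}$. For $j\in\mathbb Z$, let $G_{(j)}$ be the polymer without $g$, tilted at time $3v$ with parameter $jA/a_{3v}(3v)$. Put

$$e_j=G_{(j)}(|b_{3v}-jA|>A)+G_{(j)}\big(|b_{2v}-\tfrac23jA|>A\big).$$

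Since $a_{3v}$ is linear on $[0,3v]$, Section 2.1 and Markov's inequality give $\mathbf Ee_j\le2w/A$.

The conditional law $G(\cdot\mid y)$ of the path on $[0,3v]$, given $b_{3v}=y$, is the same under $G^g$ and under every $G_{(j)}$. By Lemma 2.1(i),

$$G(b_{2v}>z\mid y)\;G_{(j)}(b_{3v}\ge y)\le G_{(j)}(b_{2v}>z).$$

Take $z=\frac23jA+A$ and $y\in[(j-2)A,(j-1)A]$. Then $\ell>3A$ implies $b_{2v}>z$, and so

$$G(\ell>3A\mid y)\le G_{(j)}(b_{2v}>z)+G_{(j)}(b_{3v}<y)\le e_j.$$

The event $\ell<-3A$ is treated symmetrically. Only $C\Lambda/\gamma$ values of $j$ are needed to cover $|y|\le L$. Therefore

$$\bar G^g(|\ell|>3A)\le\frac{w_1}L+\frac{C\Lambda\varepsilon}{\gamma^2}\le\frac14,\tag{7.4}$$

provided $\varepsilon$ is small in terms of $\Lambda$ and $\gamma$.

*Step 3: a small tilt separates the polymers.* From now on we work in the model with $g$. Let $X,Y$ be the pair of Section 4 with $u=v$ and $\theta=21A/v$.

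In both the free and the pinned case, $\ell(a_v)=v/3$. Hence $\ell(X)$ has the annealed law of $\ell(Y)+7A$. By (7.4), these two laws are at total variation distance at least $1/2$.

After time $v$, the polymers $X$ and $Y$ have the same transition probabilities. So the total variation distance between the quenched laws of $X_{2v}$ and $Y_{2v}$ has mean at least $1/2$. The densities $f_1,f_2$ of these laws have a nondecreasing ratio, which crosses $1$ at some point $z_0$. Their distance is thus

$$\iint_{z>z_0>z'}\big(f_1(z)f_2(z')-f_1(z')f_2(z)\big)\,dz\,dz'\le\langle\operatorname{sgn}D_{2v}\rangle.$$

Take $\sigma=8\theta w_1$, which exceeds $1$ for large $v$, and $\Psi=e^{-|\Delta|/\sigma}$. By (2.1) and (7.2), $\mathbf E[1-\Psi]\le1/8$. Lemma 4.2(i) then gives

$$M(\tau>2v)=\mathbf E[\Psi\langle\operatorname{sgn}D_{2v}\rangle]\ge3/8.\tag{7.5}$$

*Step 4: conclusion.* Apply (4.1) with $\xi(x)=\int_0^xe^{-|y|/\sigma}dy$. Since $|\xi|\le\sigma$, the left-hand side is at most $\sigma w_1$.

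On the right-hand side, every time contributes a nonnegative amount by Lemma 4.2(i), and $a_v\ge v/4$ on $[2v,3v]$. Using Proposition 6.1,

$$\begin{aligned}\sigma w_1&\ge\frac v4\Big[\beta^2\int_{2v}^{3v}M(\kappa(\rho_s);\tau>s)\,ds+\frac14M(\tau>3v,\ \iota\le\rho_{3v}\le L)\Big]\\&\ge c_1v\Big[M(\tau>2v)-\mathbb P\big(|D_{3v}|\notin[\iota,L]\big)\Big],\end{aligned}$$

where $c_1>0$ depends only on $\beta$ and $Q$.

The annealed mean of $|D_{3v}|$ is at most $2w_1+\theta v$. So (7.1) and (7.3) bound the last probability by $1/8$. Together with (7.5), this gives

$$\frac{c_1v}4\le\sigma w_1=168\,C_1^2\,\Lambda\gamma\,v.$$

This is false for $\gamma=1\wedge\big(c_1/(700\,C_1^2\Lambda)\big)$. With $\varepsilon$ chosen as in Step 2 and $v_0$ large, the assumption $w<\varepsilon v^{2/3}$ is therefore impossible. $\square$
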